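\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)},leftmargin=2.4em}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\gd}{\gamma d}
\newcommand{\gl}{\gamma d^{\,\mathrm{lin}}}
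\newcommand{\ptau}{{}^{p}\tau}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Homotopy invariance of the $\Gamma$-dimension]{Homotopy invariance of the $\Gamma$-dimension of projective varieties with linear fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that homotopy equivalent smooth complex projective varieties with linear fundamental group have the same $\Gamma$-dimension. In particular, for these varieties, having a big fundamental group is a topological property. This answers, in the linear case and in every dimension, a question that had been settled only for curves and surfaces.

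We also show that a continuous map between smooth projective varieties which is an isomorphism on fundamental groups respects the perverse filtrations of their reductive Shafarevich morphisms.

The proofs rest on two results. The first says that the Higgs fields of semisimple local systems detect the reductive Shafarevich morphism. The second is a vanishing theorem of Andreotti--Frankel type for the space of isomorphisms between two local systems on two unrelated varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

\subsection{Topology and big fundamental groups}
Let $X$ be a smooth complex projective variety and let $\varrho$ be a homomorphism from $\pi_1(X)$ to a group. Campana \cite{Cam94} and Koll\'ar \cite{Kol93} attached to $\varrho$ an almost holomorphic fibration of $X$. Its fiber through a very general point is the largest subvariety $Z$ through that point such that $\pi_1(Z^{\rm norm})$ has finite image under $\varrho$. We write $\gd(X,\varrho)$ for the dimension of its base, and call $\varrho$ \emph{big} if $\gd(X,\varrho)=\dim X$. For $\varrho={\rm id}$ one obtains the \emph{$\Gamma$-dimension} $\gd(X)$ and the notion of a variety with \emph{big fundamental group}.

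These notions are defined by means of subvarieties, so they depend a priori on the complex structure. It is an open problem whether a projective manifold homeomorphic to one with big fundamental group must itself have big fundamental group; see \cite[\S1.2.3]{Den25}. Claudon \cite{Cla10} obtained a positive answer for surfaces, using Siu's theorem on fibrations over curves \cite{Siu87}. Catanese \cite[Proposition 1.4]{Cat91} proved the abelian analogue: the Albanese dimension is a homotopy invariant.

In higher dimension the known results on $\gd$ concern deformations. Koll\'ar asked how the above fibrations vary in families \cite[\S18.4]{Kol95}, and Campana and Claudon conjectured that $\gd$ is constant \cite[Conjecture 2]{Cla10}. Deng--Mese--Wang \cite{DMW24} proved that $\gd$ is lower semicontinuous in smooth projective families with linear fundamental group. They proved that it is constant when there is an almost faithful reductive representation which is rigid and integral.

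We call a group \emph{linear} if it has a representation into some $\GL_N(\C)$ with finite kernel. To state a result that needs no hypothesis on $\pi_1(X)$, we put
\[
\gl(X):=\max\{\gd(X,\varrho)\mid \varrho:\pi_1(X)\to\GL_N(\C),\ N\geq 1\}.
\]
If $\pi_1(X)$ is linear, then $\gl(X)=\gd(X)$.

\begin{thmx}[=Theorem \ref{thm:main}]\label{A}
Let $X$ and $Y$ be smooth complex projective varieties, and let $f:X\to Y$ be a continuous map which induces an isomorphism of fundamental groups. Then
\[
\gl(X)\leq \gl(Y).
\]
\end{thmx}

The inequality can be strict, as one sees from the inclusion of a smooth ample surface in an abelian threefold. Applying the theorem to a homotopy equivalence and to its inverse, we solve the above problem in the linear case.

\begin{corx}\label{B}
Let $X$ and $Y$ be homotopy equivalent (for instance, homeomorphic) smooth complex projective varieties.
\begin{enumerate}
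\item If $\pi_1(X)$ is linear, then $\gd(X)=\gd(Y)$. In particular, $X$ has big fundamental group if and only if $Y$ does.
\item If $X$ has a big complex linear representation, then so does $Y$.
\end{enumerate}
\end{corx}

By Ehresmann's theorem, Corollary \ref{B} contains the results of \cite{DMW24} on $\gd$ quoted above for projective families, with constancy in place of semicontinuity. No family joining $X$ to $Y$ is needed. We do not settle the problem for arbitrary fundamental groups.

\subsection{On the perverse filtration of the Shafarevich morphism}
By the work of Eyssidieux \cite{Eys04}, there is a morphism $s_X:X\to S_X$ with connected fibers onto a normal projective variety which contracts a subvariety $Z$ exactly when every semisimple complex local system on $X$ has finite monodromy on $Z^{\rm norm}$. We call it the \emph{reductive Shafarevich morphism}. It endows the cohomology of $X$ with the perverse filtration
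\[
P_jH^k(X,\Q):={\rm Im}\big[H^k(S_X,\ptau_{\leq j}Rs_{X*}\Q)\to H^k(X,\Q)\big].
\]
Our second result shows that this filtration is of topological nature.

\begin{thmx}[=Theorem \ref{thm:perverse}]\label{C}
Let $f:X\to Y$ be as in Theorem \ref{A}. Denote by $F_X$ and $F_Y$ general fibers of $s_X$ and $s_Y$, and by $\ell_Y\in H^2(Y,\Q)$ the pullback of an ample class on $S_Y$.
\begin{enumerate}
\item For all $j$ and $k$, one has $f^*P_jH^k(Y,\Q)\subset P_jH^k(X,\Q)$.
\item If $a\in H^k(Y,\R)$ and $f^*a|_{F_X}\neq0$, then $\ell_Y^{\dim S_X}\cup a\neq 0$. In particular, $\dim S_X\leq\dim S_Y$.
\item If $f$ is a homotopy equivalence, then $\dim S_X=\dim S_Y$, and $f_*[F_X]$ is a non-zero multiple of $[F_Y]$ in $H_*(Y,\Q)$.
\end{enumerate}
\end{thmx}

\subsection{Results in non-abelian Hodge and Morse theories}
The construction of $s_X$ in \cite{Eys04} uses harmonic maps to Bruhat--Tits buildings. These maps are singular, and they do not suit the Morse theory that we need. The following theorem allows us to work with harmonic maps to symmetric spaces alone.

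\begin{thmx}[=Theorem \ref{thm:higgs}]\label{D}
Let $X$ be a smooth projective variety, and let $g:\D\to X$ be a holomorphic disk along which the Higgs field of every semisimple local system on $X$ vanishes. Then every such local system has finite monodromy on a desingularization of the Zariski closure of $g(\D)$.
\end{thmx}

Let $V$ and $V'$ be complex local systems of the same rank on projective varieties $S$ and $S'$. We denote by $\Isom(V,V')$ the covering space of $S\times S'$ whose fiber over $(x,y)$ is the discrete set of linear isomorphisms $V_x\to V'_y$. Roughly speaking, a local system is \emph{immersive} if its harmonic map is generically an immersion, with bounded distortion, on every subvariety (see Definition \ref{def:immersive}).

\begin{thmx}[=Theorem \ref{thm:vanishing}]\label{E}
Assume that $V$ and $V'$ are immersive. Then for all constructible sheaves $\mathcal F$ on $S$ and $\mathcal F'$ on $S'$,
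\[
H^j\big(\Isom(V,V'),\mathcal F\boxtimes\mathcal F'\big)=0\quad\text{for } j>\dim\supp\mathcal F+\dim\supp\mathcal F'.
\]
\end{thmx}

This is the bound that one would have on a Stein space. However, $\Isom(V,V')$ is in general not Stein: when $V=V'$ it contains a copy of $S$. The link with topology is that, after passing to finite covers, the graph of the merely continuous map $f$ gives a cycle in such a space.

\subsection{Structure of the paper}
We collect known results in \S\ref{sec:pre}. Theorems \ref{D} and \ref{E} are proved in \S\ref{sec:higgs} and \S\ref{sec:morse}, which can be read independently. They are combined in \S\ref{sec:perverse} to give Theorem \ref{C}. In \S\ref{sec:main} we treat representations that are not semisimple and deduce Theorem \ref{A}.

\subsection*{Convention and notation}
\begin{itemize}[leftmargin=1.5em]
\item Varieties and subvarieties are complex and irreducible unless we say otherwise.
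\item Constructible sheaves are sheaves of $\Q$-vector spaces, constructible for an algebraic stratification. We keep the same symbol for a sheaf and for its pullback to a covering space.
\item $J$ denotes the complex structure on a real tangent space. A real $(1,1)$-form is identified with the corresponding $J$-invariant quadratic form.
\end{itemize}

\section{Preliminaries and notation}\label{sec:pre}

\subsection{Harmonic bundles}\label{sec:harmonic}
Let $X$ be a smooth projective variety. We use the following results of Corlette \cite{Cor88} and Simpson \cite{Sim92,Sim94}.

A semisimple local system $V$ of rank $N$ on $X$ has a harmonic metric $h$. Its flat connection is then $D=\partial+\bar\partial+\theta+\theta^*$, where $\partial+\bar\partial$ is unitary and $(E,\theta)$, with holomorphic structure $\bar\partial$, is a polystable Higgs bundle with vanishing rational Chern classes. This gives a bijection on isomorphism classes, under which irreducible local systems correspond to stable Higgs bundles. It commutes with direct sums and with pullback by morphisms of smooth projective varieties.

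The correspondence is a homeomorphism between the affine moduli space $M_B(X,N)$ and the Higgs moduli space. The points with nilpotent Higgs field form a compact subset. The points fixed by the action $\theta\mapsto t\theta$ of $\C^*$ underlie polarized complex variations of Hodge structure. If $|t|=1$, then $h$ is also harmonic for $(E,t\theta)$.

Put $D'=\partial+\theta^*$ and $D''=\bar\partial+\theta$. The operators $D$, $D'$ and $D''$ have the same harmonic forms, namely the forms killed by both $D'$ and $D''$. A $D'$-exact and $D''$-closed form is $D'D''$-exact \cite[\S2]{Sim92}.

Finally, $h$ is the same as an equivariant map $u:\widetilde X\to\GL_N(\C)/U(N)$. This map is pluriharmonic: for any K\"ahler metric on $X$,
\begin{equation}\label{eq:pluri}
\nabla du(v,v)+\nabla du(Jv,Jv)=0 .
\end{equation}
The target is simply connected and non-positively curved. We scale its metric so that $|du(v)|=|\theta(v)+\theta(v)^*|$, where the right side is the Hilbert--Schmidt norm.

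\subsection{Shafarevich morphisms}

\begin{thm}[{\cite{Eys04}, \cite[Theorem A]{DYK23}}]\label{thm:sh}
Let $V$ be a semisimple local system on a smooth projective variety $X$. There is a morphism ${\rm sh}_V$ with connected fibers from $X$ onto a normal projective variety such that $V$ has finite monodromy on every fiber, and a subvariety $Z$ is contracted if and only if $V$ has finite monodromy on $Z^{\rm norm}$.
\end{thm}

The next result is due to Koll\'ar \cite[Theorem 4.5]{Kol93}. We use it in the form given in \cite{CDY22}.

\begin{prop}\label{prop:kollar}
Let $Y$ be a smooth projective variety and let $\sigma$ be a complex linear representation of $\pi_1(Y)$. There are a smooth projective modification $Y'$ of a finite \'etale cover of $Y$ and a morphism $Y'\to T$ with connected fibers onto a smooth projective variety such that $\sigma|_{\pi_1(Y')}$ is the pullback of a big representation of $\pi_1(T)$. In particular, $\dim T=\gd(Y,\sigma)$.
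\end{prop}

By restricting and inducing representations, one sees that $\gl$ does not change under finite \'etale covers.

\subsection{Perverse filtrations}
Let $s:X\to S$ be a surjective morphism of projective varieties with connected fibers, where $X$ is smooth of dimension $n$. Define $P_jH^k(X)$ from $K:=Rs_*\Q$ as in the introduction. The following lemma holds with rational or real coefficients.

\begin{lem}\label{lem:perverse}
Let $a\in H^k(X)$, and let $\ell$ be the pullback of an ample class on $S$.
\begin{enumerate}
\item One has $a\in P_j$ if and only if $a\cup b=0$ for all $b\in P_{2n-j-1}H^{2n-k}(X)$.
\item If $a\in P_{k+\dim S-1}$, then $a$ vanishes on a general fiber of $s$.
\item If $r\geq0$ and $a\notin P_{k+r-1}$, then $\ell^r\cup a\neq0$.
\item Let $X'\to X$ be a finite \'etale cover, and let $X'\to S'\to S$ be the Stein factorisation. Then pullback maps $P_jH^k(X)$ into the subspace $P_jH^k(X')$ defined by $X'\to S'$.
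\end{enumerate}
\end{lem}

\begin{proof}
By the decomposition theorem \cite{BBD82,dCM05}, $K\simeq\bigoplus_j{}^p\mathcal H^j(K)[-j]$. Hence ${\rm Gr}^P_jH^k(X)=H^{k-j}(S,{}^p\mathcal H^j(K))$. Verdier duality exchanges ${}^p\mathcal H^j(K)$ and ${}^p\mathcal H^{2n-j}(K)$, which gives (i). Over a dense open subset of $S$ we have $\ptau_{\leq k+\dim S-1}K=\tau_{\leq k-1}K$, which gives (ii). In (iii), $a$ has non-zero image in ${\rm Gr}^P_{k+m}=H^{-m}(S,{}^p\mathcal H^{k+m}(K))$ for some $m\geq r$. On this space $\ell^m$ is injective, by the hard Lefschetz theorem for perverse cohomology \cite[Theorem 2.1.4]{dCM05}. Finally, (iv) holds because direct image under a finite morphism is exact for the perverse $t$-structure.
\end{proof}

\section{Higgs fields and the Shafarevich morphism}\label{sec:higgs}
In this section we prove Theorem \ref{D}. In \S\ref{sec:nil} and \S\ref{sec:int} we fix a morphism $\iota:Z\to X$ of smooth projective varieties.

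\subsection{Variation of spectral forms}\label{sec:nil}
On a curve, the tangent space to the base of Hitchin's integrable system is the space of holomorphic forms on the spectral curve \cite{Hit87b}. The next proof rests on a version of this fact in higher dimension.

\begin{prop}\label{prop:nilpotent}
Let $g:\D\to Z$ be a holomorphic map with Zariski dense image. Assume that $(\iota\circ g)^*\theta=0$ for the Higgs field $\theta$ of every semisimple local system on $X$. Then all the Higgs fields $\iota^*\theta$ are nilpotent.
\end{prop}

\begin{proof}
Replacing $X$ by $X\times\mathbb P^1$ if necessary, we assume that $\dim X\geq2$. It suffices to treat stable Higgs bundles of a given rank $N$. Once framed at a point, these are parametrized by a quasi-projective scheme $R$ carrying a universal family \cite{Sim94}. Let $T$ be a smooth irreducible Zariski open subset of $R_{\rm red}$. As nilpotency is a closed condition, it is enough to prove it for a dense set of $t\in T$, and we may shrink $T$ freely.

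\step{Step 1. Spectral covers.}
Let $\Sigma_t\subset T^*X$ be the set of joint eigenvalues of $\theta_t$, with its reduced structure. It is the support of a coherent sheaf whose direct image on $X$ is the vector bundle $E_t$. Hence $p:\Sigma_t\to X$ is finite and each component of $\Sigma_t$ dominates $X$. The same holds after base change to any smooth variety mapping to $X$. Choose a divisor $\Delta\subset X\times T$, containing no fiber $X\times\{t\}$, outside which the family of the $\Sigma_t$ is \'etale over $X\times T$.

Let $C\subset X$ be a general complete intersection curve of high degree. Its genus is at least two, and $\pi_1(C)\to\pi_1(X)$ is onto. After shrinking $T$, we have for every $t$:
\begin{enumerate}[label={\rm(\alph*)}]
\item the map $\pi_1(C\setminus\Delta_t)\to\pi_1(X\setminus\Delta_t)$ is onto;
\item distinct sheets of $\Sigma_t$ restrict to distinct one-forms on $C$.
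\end{enumerate}
Indeed, these are constructible conditions on the pair $(C,t)$, and for fixed $t$ they hold for general $C$. For (a) this is the Zariski--Lefschetz theorem.

Let $C_t$ and $Z_t$ be desingularizations, possibly disconnected, of the reduced fiber products $C\times_X\Sigma_t$ and $Z\times_X\Sigma_t$. We choose them to form smooth projective families over $T$. Let $\lambda$ be the pullback of the Liouville form of $T^*X$ to the total spaces of these families, and let $\lambda_t$ be its restriction to $C_t\sqcup Z_t$. The branches of $\lambda_t$ on $Z_t$ are the eigenvalues of $\iota^*\theta_t$. We must show that they vanish.

Define
\[
H_t:={\rm Im}\big[H^1(\Sigma_t,\Q)\to H^1(C_t\sqcup Z_t,\Q)\big].
\]
This is a Hodge substructure \cite{Del74}. After shrinking $T$, the $H_t$ form a local subsystem.

The projection $H_t\to H^1(C_t,\Q)$ is injective. To see this, take a class on $\Sigma_t$ which vanishes on $C_t$. By (a) it vanishes on $p^{-1}(X\setminus\Delta_t)$, hence on a desingularization of $\Sigma_t$. It therefore has weight zero \cite[8.2.5]{Del74}, and so it vanishes on $Z_t$.

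\begin{claim}\label{claim:descend}
The class of $\lambda_t$ belongs to $H_t\otimes\C$.
\end{claim}
\begin{proof}
Let $\Sigma'$ be the disjoint union of $C_t$, $Z_t$ and a desingularization of $\Sigma_t$, and let $\nu:\Sigma'\to\Sigma_t$ be the natural surjection. The Liouville form pulls back to a holomorphic, hence closed, form on $\Sigma'$. Its integral along a piecewise smooth path depends only on the image of the path under $\nu$.

Fix $\xi\in\Sigma_t$. The integral along any path in $\nu^{-1}(\xi)$ is zero. So near this fiber the form has a primitive $G$ which vanishes on the fiber. On $\Sigma'\times_{\Sigma_t}\Sigma'$, the function $G(y)-G(y')$ is constant along paths and vanishes over $\xi$. By properness it vanishes over a neighborhood of $\xi$. Thus $G$ descends to a continuous function near $\xi$. Two such local functions differ by a locally constant function. The resulting \v Cech cocycle defines a class in $H^1(\Sigma_t,\C)$ which pulls back to $[\lambda_t]$.
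\end{proof}

For $w\in T_tT$, contract $d\lambda$ with a local lift of $w$ and restrict to the fiber. Since $d\lambda$ vanishes on the fibers, this gives a well-defined holomorphic one-form $\delta_w\lambda$ on $C_t\sqcup Z_t$. Where the cover is \'etale, it is the derivative of the branches of $\lambda_t$ with respect to $t$. Its class is the Gauss--Manin derivative of $[\lambda_t]$. By Claim \ref{claim:descend}, we get $\delta_w\lambda\in H_t^{1,0}$.

\step{Step 2. For a dense set of $t$, the forms $\delta_w\lambda$ span $H^{1,0}_t$.}
Let $M$ be the moduli space of stable Higgs bundles of rank $N$ and degree zero on $C$. It is a hyperk\"ahler manifold, in which the Higgs and the Betti complex structures anticommute \cite{Hit87a}. In the Higgs structure, a tangent vector is represented by a pair $(a,\phi)$ of variations of $\bar\partial$ and $\theta$. Up to a constant, the holomorphic symplectic form is
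\[
\Omega\big((a,\phi),(a',\phi')\big)=\int_C\tr(a\wedge\phi'-a'\wedge\phi).
\]
Let $\cR\subset M$ be the set of restrictions of irreducible local systems on $X$. It is Zariski closed in the Betti structure, and it is homeomorphic to the irreducible locus of $M_B(X,N)$. In the Higgs structure it is closed, and it is constructible as the image of $R$. So it is Zariski closed there too. At a point which is smooth for both structures, the tangent space of $\cR$ is quaternionic, and $\Omega$ is non-degenerate on it. The map $T\to\cR$ is open. Hence, for a dense set of $t$, the image of $t$ is such a point and $T_tT$ maps onto the tangent space of $\cR$. We fix such a $t$.

Locally on $C\setminus\Delta_t$, let $e_j$ be the projectors onto the generalized eigenspaces of $\theta_t$, indexed by the sheets of $C_t$. Their ranks define a positive locally constant function $m$ on $C_t$. Since $H_t$ injects into $H^1(C_t)$, the pairing $\int_{C_t}m\,\beta\wedge\alpha$ between $H_t^{0,1}$ and $H_t^{1,0}$ is perfect. It is thus enough to take $\beta\in H^1(\Sigma_t,\C)$ with
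\begin{equation}\label{eq:orth}
\int_{C_t}m\,\beta\wedge\delta_w\lambda=0\quad\text{for all }w\in T_tT,
\end{equation}
and to show that the pullback of $\beta$ to $C_t$ has zero $(0,1)$-part.

The sheaf of algebras $p_*\C$ acts on $E_t$ by holomorphic endomorphisms commuting with $\theta_t$. Represent $\beta\in H^1(X,p_*\C)$ by a \v Cech cocycle $(c_{ab})$, and reglue $(E_t,\theta_t)$ by $\exp(z c_{ab})$. For small $z\in\C$ we obtain stable Higgs bundles on $X$ with vanishing Chern classes, hence a curve in $\cR$. To compute its tangent vector, use a partition of unity on $C$ which is locally constant near $C\cap\Delta_t$. It produces a closed one-form $b$ on $C_t$ which represents $\pm\beta$ and vanishes near the preimage of $\Delta_t$. The tangent vector is $(\hat b,0)$, where $\hat b=\sum_jb_j^{0,1}e_j$ and the $b_j$ are the branches of $b$.

Let $(a_w,\phi_w)$ be the image of $w\in T_tT$. The derivative $\dot e_j$ of $e_j$ in the direction $w$ exchanges the image and the kernel of $e_j$, so that $\tr(\dot e_j\theta_t)=0$. Differentiating $\tr(e_j\theta_t)=m_j\lambda_j$, we get $\tr(e_j\phi_w)=m_j\,\delta_w\lambda_j$. Therefore
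\[
\Omega\big((\hat b,0),(a_w,\phi_w)\big)=\int_{C_t}m\,b\wedge\delta_w\lambda .
\]
By \eqref{eq:orth} and non-degeneracy, the class of $(\hat b,0)$ is zero. This means that $\hat b=\bar\partial\xi$ for a smooth endomorphism $\xi$ of $E_t|_C$ which commutes with the Higgs field on $C$. By (b), $\xi$ commutes with the $e_j$. The functions $\tr(e_j\xi)$ are then sums of eigenvalues of $\xi$, so they are bounded. They are holomorphic on punctured neighborhoods of the points over $\Delta_t$. Hence they define a smooth function on $C_t$, whose $\bar\partial$ is $m\,b^{0,1}$. This finishes Step 2.

\step{Step 3. End of proof.}
Let $Z'$ be a connected component of $Z_t$. A small disk in $\D$ is mapped by $g$ into the open subset of $Z$ over which $Z_t$ is finite \'etale. Lift it to a map $g'$ into $Z'$. The image of $g'$ is Zariski dense. By hypothesis, the eigenvalues of $\iota^*\theta_{t'}$ vanish along $g$ for every $t'\in T$. Hence $g'^*\delta_w\lambda=0$ for all $w$. By Step 2, every form in $H_t^{1,0}$ vanishes along $g'$.

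The image $H'$ of $H_t$ in $H^1(Z',\Q)$ is a rational Hodge substructure. It is therefore the pullback of $H^1(A,\Q)$ under a morphism $Z'\to A$ to a quotient of the Albanese variety. This morphism is constant along $g'$, and so it is constant. Thus $H'=0$, and $\lambda_t=0$ on $Z'$ by Claim \ref{claim:descend}.
\end{proof}

\subsection{Integrality of restrictions}\label{sec:int}
The following proof adapts the counting argument of Esnault--Groechenig \cite{EG18}.

\begin{prop}\label{prop:integral}
Assume that $\iota^*:M_B(X,N)\to M_B(Z,N)$ has finite image for every $N$. Then for every semisimple local system $V$ on $X$, the traces of the monodromy of $\iota^*V$ are algebraic integers.
\end{prop}

We recall the arithmetic results that we need. Spread out $\iota:Z\to X$ to a morphism of smooth projective schemes with geometrically connected fibers over a finitely generated subring of $\C$. Let $x$ be a closed point of its spectrum, and write $X_x$ and $X_{\bar x}$ for the fiber and the geometric fiber. The specialization map $\pi_1(X)\to\pi_1^{\text{\'et}}(X_{\bar x})$ has dense image, and likewise for $Z$. Through it, lisse sheaves on $X_x$ give local systems on $X$.

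\begin{enumerate}[label={\rm(A\arabic*)},leftmargin=3em]
\item Fix $N$ and a character $\delta$ of $\pi_1(X)$ of finite order. Let $l$ be a large prime, and let the characteristic of $x$ be large with respect to $l$. Consider the moduli space of irreducible $\overline\Q_l$-local systems of rank $N$ and determinant $\delta$. After a finite extension of the residue field of $x$, each irreducible component of this space contains a point which comes from a lisse sheaf on $X_x$ with determinant of finite order.

This is due to de Jong--Esnault and relies on \cite{Gai07}. In \cite[\S2.2]{dJE24} such a lift is constructed for any closed point of characteristic $l\geq3$ at which the reduced moduli scheme is smooth over $\Z$. For large $l$, each component specializes to such a point lying on no other component.

\item A geometrically irreducible lisse $\overline\Q_l$-sheaf on $X_x$ with determinant of finite order is pure of weight zero. Let $l'$ be a prime different from the characteristic, and fix an isomorphism $\overline\Q_l\simeq\overline\Q_{l'}$. Then the sheaf has a \emph{companion}, that is, a lisse $\overline\Q_{l'}$-sheaf with the same characteristic polynomials of Frobenius \cite{Laf02,Dri12}.

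\item Let $\mathcal A$ and $\mathcal B$ be lisse sheaves, pure of weight zero, on a smooth projective geometrically connected variety of dimension $d$ over $\mathbb F_q$. They are geometrically semisimple. The dimension of the space of geometric homomorphisms between them is the number of poles of the $L$-function of $\mathcal A^\vee\otimes\mathcal B$ of absolute value $q^{-d}$, counted with multiplicity \cite{Del80}. In particular, this dimension is unchanged on passing to companions.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:integral}]
We may assume that $V$ is irreducible, of rank $N$. By the case $N=1$ of the hypothesis, the characters in the identity component of $\Hom(\pi_1(X),\C^*)$ are trivial on $Z$. Twisting by one of them, we may assume that $\det V$ has finite order.

For a field $k$ isomorphic to $\C$, consider the irreducible $k$-local systems of rank $N$ on $X$ with determinant of finite order. Let $\cS(k)$ be the set of isomorphism classes of their pullbacks to $Z$. It is finite, and its cardinality $m$ does not depend on $k$. As $\cS(\C)$ is stable under ${\rm Aut}(\C)$, the traces of its elements are algebraic numbers.

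Fix a prime $l'$. Finitely many determinants suffice to obtain all of $\cS(\C)$, and $\iota^*$ is constant on each irreducible component of the moduli spaces. By (A1) we can choose $l$, a point $x$ of characteristic different from $l'$, and geometrically irreducible lisse sheaves $\cV_1,\dots,\cV_m$ on $X_x$ with determinants of finite order, whose pullbacks to $Z$ are the $m$ elements of $\cS(\overline\Q_l)$.

Let $\cV'_1,\dots,\cV'_m$ be their $l'$-adic companions. Their determinants have finite order. Two semisimple objects $\mathcal A$ and $\mathcal B$ are isomorphic exactly when $\Hom(\mathcal A,\mathcal B)$, $\End\mathcal A$ and $\End\mathcal B$ have the same dimension. So (A3) shows that the $\cV'_i$ are geometrically irreducible, and that their pullbacks to $Z_{\bar x}$ are pairwise non-isomorphic. They therefore give all $m$ elements of $\cS(\overline\Q_{l'})$. Lisse sheaves have compact monodromy, so all these elements have traces in $\overline\Z_{l'}$. Since $l'$ is arbitrary, the proposition follows.
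\end{proof}

\subsection{Proof of Theorem \ref{D}}

\begin{thm}[=Theorem \ref{D}]\label{thm:higgs}
Let $g:\D\to X$ be a holomorphic map to a smooth projective variety such that $g^*\theta=0$ for the Higgs field of every semisimple local system on $X$. Let $\iota:Z\to X$ be a desingularization of the Zariski closure of $g(\D)$. Then $\iota^*V$ has finite monodromy for every semisimple $V$.
\end{thm}

\begin{proof}
The map $g$ lifts to $Z$. By Proposition \ref{prop:nilpotent}, the image of $M_B(X,N)$ in $M_B(Z,N)$ is relatively compact. It is also constructible, and $M_B(Z,N)$ is affine. So it is finite, and Proposition \ref{prop:integral} applies.

Let $\tau$ be the direct sum of the finitely many conjugates of $\iota^*V$ under ${\rm Aut}(\C)$. It is the pullback of a semisimple local system on $X$, and its traces lie in $\Z$. Its monodromy group $\Lambda$ is discrete. Indeed, $\Lambda$ spans a semisimple matrix algebra, on which the trace form is non-degenerate. If $\gamma_1,\dots,\gamma_r\in\Lambda$ is a basis of this algebra, the linear isomorphism $a\mapsto(\tr a\gamma_i)_i$ sends $\Lambda$ into $\Z^r$.

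The $\C^*$-orbit of $\tau$ lies in the finite image of $\iota^*$, so it is a point. Hence $\tau$ underlies a polarized complex variation of Hodge structure. The differential of its period map is the Higgs field, so the period map takes a constant value $o$ on a lift of the disk. The orbit $\Lambda\cdot o$ is closed and discrete in the period domain. Its preimage descends to a closed analytic subset of $Z$ containing the disk, which must be $Z$. Thus the period map is constant, and $\Lambda$ is a discrete subgroup of the compact stabilizer of $o$.
\end{proof}

\subsection{Saturated local systems}
For a semisimple local system $V$ on $X$ with Higgs bundle $(E,\theta)$, let $\mathcal I_V\subset\Omega^1_X$ be the coherent subsheaf generated by the matrix entries of $\theta$. We have $\mathcal I_{V\oplus V'}=\mathcal I_V+\mathcal I_{V'}$. By noetherianity there is a $V_0$, with Higgs bundle $(E_0,\theta_0)$, such that $\mathcal I_{V_0}$ contains every $\mathcal I_V$. As $X$ is compact, for each $V$ there is a constant $C_V$ with
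\begin{equation}\label{eq:dominate}
|\theta(v)|\leq C_V|\theta_0(v)|\quad\text{for all } v\in TX.
\end{equation}
Let $V_0'$ be the local system of $(E_0,\sqrt{-1}\,\theta_0)$.

\begin{dfn}
A semisimple local system on $X$ is \emph{saturated} if it has a direct summand $V_0\oplus V_0'$ as above.
\end{dfn}

\begin{prop}\label{prop:saturated}
Let $V$ be saturated. Then ${\rm sh}_V=s_X$. Moreover, there are a harmonic map $u$ for $V$, a closed semipositive $(1,1)$-form $q$ on $X$ and a constant $\kappa\geq1$ such that
\begin{equation}\label{eq:distortion}
q(v)\leq|du(v)|^2\leq\kappa\,q(v)\quad\text{for all }v\in TX.
\end{equation}
If $\iota:Z\to X$ is a morphism from a smooth projective variety and $s_X\circ\iota$ is generically finite onto its image, then $\iota^*q$ is positive definite on a dense Zariski open subset of $Z$.
\end{prop}

\begin{proof}
If a curve is contracted by ${\rm sh}_V$, then $\theta_0$ vanishes along it. By \eqref{eq:dominate} and Theorem \ref{thm:higgs}, it is contracted by $s_X$. The converse is clear, so ${\rm sh}_V=s_X$.

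Put $q(v)=4|\theta_0(v)|^2$. This is a multiple of the closed form $\sqrt{-1}\tr(\theta_0\wedge\theta_0^*)$. By the parallelogram law, the two summands $V_0$ and $V_0'$ contribute
\[
|\theta_0(v)+\theta_0(v)^*|^2+|\theta_0(v)-\theta_0(v)^*|^2=q(v)
\]
to $|du(v)|^2$. Together with \eqref{eq:dominate}, this gives \eqref{eq:distortion}.

Suppose that $\iota^*\theta_0:TZ\to\iota^*\End E_0$ is not generically injective. On some open set where $s_X\circ\iota$ is an immersion, its kernel contains a nowhere vanishing holomorphic vector field. By \eqref{eq:dominate}, all Higgs fields vanish along an integral curve of this field. By Theorem \ref{thm:higgs}, $s_X\circ\iota$ is constant on that curve, a contradiction.
\end{proof}

\section{A vanishing theorem for pairs of local systems}\label{sec:morse}
In this section we prove Theorem \ref{E}. As in the theorems of Andreotti--Frankel \cite{AF59} and Frankel \cite{Fra61}, we estimate the index of a squared distance function. Here the distance is measured between the images of two pluriharmonic maps.

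\begin{dfn}\label{def:immersive}
A complex local system $V$ on a projective variety $S$ is \emph{immersive} if for every subvariety $T\subset S$ there exist
\begin{itemize}[leftmargin=1.5em]
\item a generically finite surjective morphism $Z\to T$ from a smooth projective variety, such that the pullback of $V$ is semisimple;
\item a harmonic map $u$ for this pullback;
\item a smooth closed semipositive $(1,1)$-form $q$ on $Z$, positive definite on a dense Zariski open subset,
\end{itemize}
such that $q\leq|du|^2\leq\kappa q$ for some constant $\kappa\geq 1$.
\end{dfn}

These conditions are preserved when $Z$ is replaced by a smooth modification.

\subsection{A lemma on quadratic forms}
It is essential that the constant in the next lemma does not depend on $B_1$ and $B_2$.

\begin{lem}\label{lem:linear}
For $i=1,2$, let $(T_i,q_i)$ be a Hermitian space of complex dimension $n_i$, and let $B_i$ be a real quadratic form on $T_i$ with $B_i(Jv)=-B_i(v)$. Let $L_i$ be a real linear map from $T_i$ to a fixed Euclidean space, with $q_i(v)\leq|L_iv|^2\leq\kappa q_i(v)$ for some $\kappa\geq1$. Put $n=n_1+n_2$ and $\varepsilon=(8\kappa+1)^{-n-1}$. Then $T_1\oplus T_2$ has a real subspace of dimension at least $n$ on which
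\[
|L_1v_1-L_2v_2|^2+B_1(v_1)+B_2(v_2)\geq\varepsilon\big(q_1(v_1)+q_2(v_2)\big).
\]
\end{lem}

\begin{proof}
Each $B_i$ is the real part of a complex quadratic form. So there are unitary coordinates $x_k+\sqrt{-1}y_k$ on $T_i$ with $B_i=\sum_k\mu_k(x_k^2-y_k^2)$ and $\mu_k\geq0$. There are $n$ numbers $\mu_k$ in all. Put $C=8\kappa+1$. For some $\tau\in\{C^{-1},\dots,C^{-n-1}\}$, none of them lies in $(\tau,C\tau]$.

Let $K_i\subset T_i$ be the complex span of the coordinate axes with $\mu_k\leq\tau$. Let $P_i$ be the real span of the $x_k$-axes with $\mu_k>C\tau$. By symmetry we may assume that $\dim K_1\geq\dim K_2$. Then $K_1\oplus P_1\oplus P_2$ has real dimension at least $n$.

Write a vector of this space as $v=k+p$ with $k\in K_1$ and $p\in P_1\oplus P_2$. Denote by $\|\cdot\|$ the norm of $q_1\oplus q_2$, and put $L(v_1,v_2)=L_1v_1-L_2v_2$. We have
\[
(B_1\oplus B_2)(v)\geq-\tau\|k\|^2+C\tau\|p\|^2,\qquad
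|Lv|^2\geq\tfrac12|Lk|^2-|Lp|^2\geq\tfrac12\|k\|^2-2\kappa\|p\|^2 .
\]
Since $4\tau\leq1$, it follows that
\[
|Lv|^2+(B_1\oplus B_2)(v)\geq4\tau|Lv|^2+(B_1\oplus B_2)(v)\geq\tau\|v\|^2\geq\varepsilon\|v\|^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{E}}

\begin{thm}[=Theorem \ref{E}]\label{thm:vanishing}
Let $V_1$ and $V_2$ be immersive local systems of the same rank on projective varieties $S_1$ and $S_2$. For constructible sheaves $\mathcal F_i$ on $S_i$,
\[
H^j\big(\Isom(V_1,V_2),\mathcal F_1\boxtimes\mathcal F_2\big)=0\quad\text{for }j>\dim\supp\mathcal F_1+\dim\supp\mathcal F_2 .
\]
Consequently, if $K_i\in{}^pD^{\leq a_i}(S_i)$ are bounded constructible complexes, then $H^j(\Isom(V_1,V_2),K_1\boxtimes K_2)=0$ for $j>a_1+a_2$.
\end{thm}

\begin{proof}
The second assertion follows from the first, since $\dim\supp\mathcal H^k(K_i)\leq a_i-k$.

\step{Step 1. Reduction to complements of normal crossing divisors.}
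We work on one factor and drop the index $i$. Let $T$ be a component of $\supp\mathcal F$, and choose $\nu:Z\to T$, $u$ and $q$ as in Definition \ref{def:immersive}. Let $U\subset T$ be a non-empty smooth Zariski open subset of $\supp\mathcal F$ such that $\mathcal F|_U$ is a local system, $\nu$ is finite \'etale over $U$, and $q$ is positive definite on $\nu^{-1}(U)$.

The class of $q$ is nef and has positive volume. By \cite{DP04}, it contains a K\"ahler current with analytic singularities. Shrink $U$ so that these singularities lie over $T\setminus U$. Then add small logarithmic poles along $\nu^{-1}(T\setminus U)$, and modify $Z$ over $T\setminus U$. In this way we arrange that $D:=\nu^{-1}(T\setminus U)$ is a simple normal crossing divisor, and that $[q]$ is the sum of a K\"ahler class and a combination of all components of $D$ with positive coefficients. By the $\partial\bar\partial$-lemma, there are a K\"ahler metric $g$ on $Z$ and a smooth function $\psi\leq0$ on $Z\setminus D$ such that
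\begin{equation}\label{eq:psi}
\tfrac12\big(\Hess\psi(v,v)+\Hess\psi(Jv,Jv)\big)=g(v)-q(v).
\end{equation}
Where $D=\{z_1\cdots z_r=0\}$, the function $\psi$ is $\sum_{k\leq r}c_k\log|z_k|$ plus a smooth function, with all $c_k>0$.

The local system $\mathcal F|_U$ is a direct summand of $\nu_*\nu^*\mathcal F|_U$. By noetherian induction, $\mathcal F$ is a successive extension of direct summands of complexes $R\nu_*j_!\cL$. Here $(Z,D)$ is as above, $j:Z\setminus D\to Z$ is the inclusion, $\cL$ is a local system, and $\dim Z\leq\dim\supp\mathcal F$.

By proper base change we are reduced to the following situation. We have $(Z_i,D_i,u_i,q_i,g_i,\psi_i)$ as above for $i=1,2$, and we put $n=\dim Z_1+\dim Z_2$. Let $W$ be a connected component of the pullback of $\Isom(V_1,V_2)$ to $Z_1\times Z_2$. Let $j:W^\circ\to W$ be the inclusion of the preimage of $(Z_1\setminus D_1)\times(Z_2\setminus D_2)$. For a $\Q$-local system $\cL$ on $W^\circ$, we must prove that
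\begin{equation}\label{eq:goal}
H^k(W,j_!\cL)=0\quad\text{for }k>n .
\end{equation}

\step{Step 2. A function whose Hessian has $n$ positive directions.}
Give $W$ the complete K\"ahler metric induced by $g_1\oplus g_2$. A point of $W$ identifies a fiber of $V_1$ with a fiber of $V_2$. Hence the two harmonic metrics can be compared at that point, and
\[
\varphi:=\tfrac12\,{\rm dist}(u_1,u_2)^2
\]
is a well-defined smooth function on $W$. It need not be proper, because the monodromy groups need not be discrete. We therefore also choose a smooth proper function $\chi:W\to[0,\infty)$ with bounded gradient and Hessian. Such a function exists on any connected cover of a compact manifold, by smoothing the distance to a point.

Put $\Psi=\psi_1+\psi_2$. Take a constant $\kappa$ which works for both factors, and let $\varepsilon$ be as in Lemma \ref{lem:linear}. Choose $\delta>0$ with $\delta\,|\Hess\chi|\leq\varepsilon/2$, and define
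\[
\Phi:=\varphi+\varepsilon\Psi+\delta\chi:W\to[-\infty,\infty).
\]
This function is continuous, smooth on $W^\circ$, and equal to $-\infty$ exactly on $W\setminus W^\circ$.

\begin{claim}\label{claim:index}
At each point of $W^\circ$, $\Hess\Phi$ is positive definite on a real subspace of dimension at least $n$.
\end{claim}
\begin{proof}
Let $c:[0,1]\to\GL_N(\C)/U(N)$ be the geodesic joining the values of $u_2$ and $u_1$, and let $\Pi$ be parallel transport along $c$. Let $\xi$ be the Jacobi field along $c$ with end values $w_2$ and $w_1$. The curvature is non-positive, so the second variation formula gives
\[
\Hess(\tfrac12{\rm dist}^2)(w_1,w_2)\geq\int_0^1|\xi'|^2\geq|w_1-\Pi w_2|^2 .
\]
In the chain rule for $\Hess\varphi$, the remaining terms are linear functions of $\nabla du_1(v_1,v_1)$ and of $\nabla du_2(v_2,v_2)$. By \eqref{eq:pluri} they change sign under $J$. Combining this with \eqref{eq:psi}, we find that for $v=(v_1,v_2)$,
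\[
\Hess\Phi(v,v)\geq|du_1(v_1)-\Pi\,du_2(v_2)|^2+B_1(v_1)+B_2(v_2)-\varepsilon\big(q_1(v_1)+q_2(v_2)\big)+\tfrac\varepsilon2|v|^2,
\]
where $B_i(Jv_i)=-B_i(v_i)$. Now apply Lemma \ref{lem:linear}.
\end{proof}

\step{Step 3. Morse theory.}
By the local form of $\Psi$, the norm $|d\Psi|$ grows exponentially in $|\Psi|$ as $\Psi\to-\infty$. So there is $A\geq1$ such that
\begin{equation}\label{eq:gradient}
|d\Psi|\geq\Psi^2\quad\text{on }\cN^\circ:=\{-\infty<\Psi\leq-A\}.
\end{equation}
For $b\in\R$ put $W^\circ_b=W^\circ\cap\{\Phi\leq b\}$. On $W_b^\circ$ we have $\varphi+\delta\chi\leq b+\varepsilon|\Psi|$. Since the $du_i$ are bounded, we also have $|d\varphi|\leq C\sqrt\varphi$ for a constant $C$. Hence there is a constant $A_b$ such that $|d\Phi|\geq1$ on $W^\circ_b\cap\{\Psi\leq-A_b\}$. The set $W^\circ_b\cap\{\Psi\geq-A_b\}$ is compact, because $\chi$ is bounded on it.

Let $a<b$ be regular values of $\Phi$. The set $\{a\leq\Phi\leq b\}$ is closed in $W$, hence complete, and $|d\Phi|\geq1$ outside a compact subset of it. Morse theory therefore applies \cite{Pal63}. After a $C^2$-small perturbation with compact support in $\{a<\Phi<b\}$, the critical points in this region are non-degenerate. By Claim \ref{claim:index} their indices are at most $2n-n=n$. Thus, up to homotopy, $W^\circ_b$ is obtained from $W^\circ_a$ by attaching cells of dimension at most $n$. Letting $b\to\infty$, we get
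\begin{equation}\label{eq:morse}
H_k(W^\circ,W^\circ_a;\cL^\vee)=0\quad\text{for }k>n .
\end{equation}

\step{Step 4. End of proof.}
Choose the regular value $a$ below $-\varepsilon A$, so that $W^\circ_a\subset\cN^\circ$. The flow of $-\nabla\Psi/|\nabla\Psi|^2$ on $\cN^\circ$ lowers $\Psi$ at unit rate. By \eqref{eq:gradient}, its trajectories have length at most $\int_A^\infty t^{-2}dt\leq1$. A compact subset of $\cN^\circ$ therefore stays in a compact subset of $W$, where $\varphi+\delta\chi$ is bounded. So it is carried into $W^\circ_a$ in finite time. Applying this to the boundary of a relative cycle, we see that
\[
H_k(W^\circ,W^\circ_a;\cL^\vee)\to H_k(W^\circ,\cN^\circ;\cL^\vee)
\]
is onto. By \eqref{eq:morse} and duality, $H^k(W^\circ,\cN^\circ;\cL)=0$ for $k>n$.

Let $\cN=\{\Psi\leq-A\}\subset W$ and $\partial\cN=\{\Psi=-A\}$. The flow identifies $\partial\cN\times[0,\infty)$ with $\cN^\circ$. By \eqref{eq:gradient} the trajectories converge uniformly. So this identification extends to a proper map $\partial\cN\times[0,\infty]\to\cN$, which sends $\partial\cN\times\{\infty\}$ into $W\setminus W^\circ$. A half-line has no cohomology with compact supports, and hence $H^*(\cN,j_!\cL)=0$. By excision,
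\[
H^k(W,j_!\cL)=H^k(W,\cN;j_!\cL)=H^k(W^\circ,\cN^\circ;\cL).
\]
This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:perverse}

\begin{thm}[=Theorem \ref{C}]\label{thm:perverse}
Let $f:X\to Y$ be a continuous map of smooth projective varieties which induces an isomorphism of fundamental groups.
\begin{enumerate}
\item For all $j$ and $k$, one has $f^*P_jH^k(Y,\Q)\subset P_jH^k(X,\Q)$.
\item If $a\in H^k(Y,\R)$ and $f^*a|_{F_X}\neq0$, then $\ell_Y^{\dim S_X}\cup a\neq0$. In particular, $\dim S_X\leq\dim S_Y$.
\item If $f$ is a homotopy equivalence, then $\dim S_X=\dim S_Y$, and $f_*[F_X]$ is a non-zero multiple of $[F_Y]$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1. Choice of local systems.}
Identify the two fundamental groups by $f_*$ and call them $\pi$. Let $\varrho$ be the direct sum of a representation of $\pi$ which is saturated on $X$ and one which is saturated on $Y$. Then $\varrho$ is saturated on both. By Selberg's lemma, $\pi$ has a subgroup of finite index whose image under $\varrho$ is torsion free. Let $X'\to X$ and $Y'\to Y$ be the corresponding covers, and let $f':X'\to Y'$ be the lift of $f$. Let $s_1:X'\to S_1$ and $s_2:Y'\to S_2$ be the fibrations in the Stein factorisations of $X'\to S_X$ and $Y'\to S_Y$.

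By Theorem \ref{thm:sh} and Proposition \ref{prop:saturated}, $\varrho$ has finite, hence trivial, monodromy on each fiber of $s_i$. As $s_i$ is proper with connected fibers, the local system defined by $\varrho$ has the form $s_i^*V_i$ for a local system $V_i$ on $S_i$. Every subvariety of $S_1$ is the image of a subvariety of $X'$ of the same dimension. Applying Proposition \ref{prop:saturated} to a desingularization of the latter, we see that $V_1$ is immersive. The same holds for $V_2$.

\step{Step 2. The graph of $f'$.}
Put $W=\Isom(V_1,V_2)$, and let $W'=\Isom(s_1^*V_1,s_2^*V_2)$ be its pullback to $X'\times Y'$. Since $s_1^*V_1\simeq f'^*s_2^*V_2$, the map $({\rm id},f'):X'\to X'\times Y'$ lifts to $W'$. By proper base change and the K\"unneth formula,
\[
H^*(W',\Q)=H^*(W,Rs_{1*}\Q\boxtimes Rs_{2*}\Q).
\]
Let $n=\dim X$. Take $a\in P_jH^k(Y)$ and $b\in P_{2n-j-1}H^{2n-k}(X)$, and let $a'$ and $b'$ be their pullbacks to $Y'$ and $X'$. By Lemma \ref{lem:perverse}(iv), the pullback of $b'\times a'$ to $W'$ comes from
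\[
H^{2n}\big(W,\ \ptau_{\leq2n-j-1}Rs_{1*}\Q\boxtimes\ptau_{\leq j}Rs_{2*}\Q\big).
\]
This group is zero by Theorem \ref{thm:vanishing}. Pulling back along the lifted graph, we get $b'\cup f'^*a'=0$, and hence $b\cup f^*a=0$. Now (i) follows from Lemma \ref{lem:perverse}(i).

\step{Step 3. Consequences.}
Let $r=\dim S_X$, and let $a$ be as in (ii). By Lemma \ref{lem:perverse}(ii), $f^*a\notin P_{k+r-1}$. By (i), $a\notin P_{k+r-1}$. By Lemma \ref{lem:perverse}(iii), $\ell_Y^r\cup a\neq0$. The case $a=1$ gives $r\leq\dim S_Y$.

If $f$ is a homotopy equivalence, then $\dim X=\dim Y$, and $r=\dim S_Y$ by symmetry. The class $\ell_Y^r$ is then Poincar\'e dual to a positive multiple of $[F_Y]$. By (ii), a class of degree $2(n-r)$ which vanishes on $[F_Y]$ also vanishes on the non-zero class $f_*[F_X]$. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:main}
A linear representation can have infinite monodromy on the fibers of $s_X$. Following Eyssidieux--Katzarkov--Pantev--Ramachandran \cite{EKPR12}, we control this monodromy by the first cohomology of semisimple local systems. We then convert it into a class in group cohomology, to which Theorem \ref{thm:perverse}(ii) applies.

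\subsection{Non-semisimple representations}
The next lemma is an instance of formality \cite{GM88,Sim92}. We include the proof.

\begin{lem}\label{lem:formal}
Let $\iota:Z\to X$ be a morphism of smooth projective varieties. Let $\varrho$ be a complex linear representation of $\pi_1(X)$, with semisimplification $V$. Assume that $\iota^*V$ is trivial, and that $H^1(X,\End V)\to H^1(Z,\iota^*\End V)$ is zero. Then $\iota^*\varrho$ is trivial.
\end{lem}

\begin{proof}
Choose a smooth splitting of a Jordan--H\"older filtration of the flat bundle of $\varrho$. This identifies the bundle with $V=\bigoplus V_m$, and its connection with $D+a$. Here $a=\sum_{i\geq1}a_i$, where $a_i$ is a one-form with values in $\mathfrak n_i=\bigoplus_m\Hom(V_{m+i},V_m)$. Flatness means that $Da+a\wedge a=0$.

We first arrange that $D'a=0$. Suppose that $D'a_j=0$ for $j<i$. Then $D''D'a_i=DD'a_i=D'(a\wedge a)_i=0$. Hence $D'a_i=D'D''\xi=D'D\xi$ for a section $\xi$ of $\mathfrak n_i$. The gauge transformation $1-\xi$ replaces $a_i$ by $a_i-D\xi$ and leaves the lower terms unchanged. We conclude by induction on $i$.

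Now $a=\alpha+D'b$ with $\alpha$ harmonic. The form $\iota^*\alpha$ is harmonic and its class is zero, so it vanishes. The Higgs field vanishes on $Z$, so $\iota^*a=\partial(\iota^*b)$ in a flat frame of $\iota^*V$. Suppose that $\iota^*a_j=0$ for $j<i$. Then $\iota^*a_i$ is closed by flatness. Thus $\iota^*b_i$ is pluriharmonic, hence constant, and $\iota^*a_i=0$. By induction, $\iota^*a=0$.
\end{proof}

\begin{prop}\label{prop:class}
Let $X$ be a smooth projective variety, and let $\varrho$ be a complex linear representation of $\pi=\pi_1(X)$ whose semisimplification has torsion free image. Then there are an integer $k\geq0$, a complex linear representation $\sigma$ of $\pi$, and a class $\eta\in H^2(\sigma(\pi),\R)$ such that the pullback of $\eta^k$ to $F_X$ is non-zero and
\[
\gd(X,\varrho)\leq\dim S_X+k .
\]
\end{prop}

\begin{proof}
Let $F=F_X$ be a very general fiber. Consider all semisimple local systems $U$ on $X$ which are trivial on $F$, and all classes $\alpha\in H^1(X,U)$. Let $H\subset H^1(F,\C)$ be spanned by the components of the classes $\alpha|_F$ in flat frames. This subspace is stable under ${\rm Aut}(\C)$, so it is defined over $\Q$. Taking a direct sum, we find a single pair $(U,\alpha)$ whose components span $H$.

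\step{Step 1. $H$ is a Hodge substructure.}
Let $(E,\theta,h)$ be the harmonic bundle of $U$, and represent $\alpha$ by a harmonic form. Decomposing the equations $D'\alpha=D''\alpha=0$ into types, we see that
\[
\alpha^c:=\alpha^{1,0}-\alpha^{0,1}
\]
is killed by $\bar\partial-\theta$ and by $\partial-\theta^*$. Thus $\alpha^c$ is harmonic for the local system $U^-$ of $(E,-\theta,h)$. Since $\theta|_F=0$, the local systems $U$ and $U^-$ have a common unitary flat frame on $F$. In this frame the components of $\alpha|_F$ and $\alpha^c|_F$ are $a_e+\bar b_e$ and $a_e-\bar b_e$, where $a_e$ and $b_e$ are holomorphic one-forms. Both families lie in $H$. Hence $H$ is a rational Hodge substructure, and the $a_e$ and $b_e$ span $H^{1,0}$.

Let $\beta:F\to A$ be the morphism to the quotient of the Albanese variety of $F$ with $H^1(A,\C)=H$. Put $k=\dim\beta(F)$.

\step{Step 2. Construction of $\eta$.}
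The metric $h$ gives a flat pairing $U\otimes\overline{U^-}\to\C$. The form
\[
\omega:={\rm Re}\big(\sqrt{-1}\,h(\alpha\wedge\alpha^c)\big)
\]
is therefore closed. The classes $\alpha\in H^1(\pi,U)$ and $\overline{\alpha^c}\in H^1(\pi,\overline{U^-})$ define two affine actions of $\pi$, which we regard as linear representations in one more dimension. Let $\sigma$ be their direct sum. Both classes come from the group $\sigma(\pi)$. So $[\omega]$ is the pullback of a class $\eta\in H^2(\sigma(\pi),\R)$.

On $F$ we compute
\[
\omega|_F={\rm Re}\sum_e\sqrt{-1}\,(a_e+\bar b_e)\wedge(\bar a_e-b_e)=\sqrt{-1}\sum_e\big(a_e\wedge\bar a_e+b_e\wedge\bar b_e\big).
\]
This is the pullback under $\beta$ of a K\"ahler form on $A$. Hence $[\omega]^k|_F\neq0$.

\step{Step 3. The inequality.}
Let $V$ be the semisimplification of $\varrho$. Its monodromy on $F$ is finite and torsion free, hence trivial. Let $Z$ be a component of a very general fiber of $F\to\beta(F)$. The classes in $H$ vanish on $Z$. By the definition of $H$, the map $H^1(X,\End V)\to H^1(Z,\End V)$ is therefore zero. By Lemma \ref{lem:formal}, $\varrho$ is trivial on $Z$. As $Z$ passes through a very general point of $X$ and has codimension $\dim S_X+k$, the inequality follows.
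\end{proof}

\subsection{End of the proof}

\begin{thm}[=Theorem \ref{A}]\label{thm:main}
Let $f:X\to Y$ be a continuous map of smooth projective varieties which induces an isomorphism of fundamental groups. Then $\gl(X)\leq\gl(Y)$.
\end{thm}

\begin{proof}
Write $\pi$ for the common fundamental group, and choose a linear representation $\varrho$ with $\gd(X,\varrho)=\gl(X)$. After replacing $X$ and $Y$ by the finite \'etale covers attached to a subgroup of $\pi$, we may assume that the semisimplification of $\varrho$ has torsion free image. Put $r=\dim S_X$, and take $k$, $\sigma$ and $\eta$ from Proposition \ref{prop:class}. Then $\gl(X)\leq r+k$.

Let $\eta_Y\in H^2(Y,\R)$ be the pullback of $\eta$. Then $f^*\eta_Y$ is the pullback of $\eta$ to $X$, so $f^*\eta_Y^k|_{F_X}\neq0$. By Theorem \ref{thm:perverse}(ii),
\begin{equation}\label{eq:nonzero}
\ell_Y^r\cup\eta_Y^k\neq0\quad\text{in }H^{2r+2k}(Y,\R).
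\end{equation}

Let $\sigma'$ be the direct sum of $\sigma$ and a representation which is saturated on $Y$. Apply Proposition \ref{prop:kollar} to $\sigma'$ to obtain $Y'\to T$. Since $\sigma|_{\pi_1(Y')}$ factors through $\pi_1(T)$, the pullback of $\eta_Y$ to $Y'$ comes from $T$. By Proposition \ref{prop:saturated}, the general fibers of $Y'\to T$ are contracted by $Y'\to S_Y$. Hence $Y'\to S_Y$ factors through $T$ after we replace $T$ and $Y'$ by smooth modifications, which does not change their fundamental groups. The pullback of $\ell_Y$ then comes from $T$ as well.

The map $Y'\to Y$ is surjective and generically finite, so it is injective on real cohomology. By \eqref{eq:nonzero}, we get $H^{2r+2k}(T,\R)\neq0$. We conclude that
\[
\gl(X)\leq r+k\leq\dim T=\gd(Y,\sigma')\leq\gl(Y).\qedhere
\]
\end{proof}

\begin{rem}
In Corollary \ref{B}(ii), one cannot always use the same representation on $X$ and on $Y$. Let $X$ be a simple abelian surface and let $Y=E\times E$, where $E$ is an elliptic curve. These surfaces are diffeomorphic. Take a character of infinite order which factors through the first projection of $Y$. It is not big on $Y$. It is big on $X$, since the fundamental group of the normalization of any curve in $X$ has image of finite index in $\pi_1(X)$. This is why we enlarge representations to saturated ones in the proof.
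\end{rem}

\end{document}
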